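\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theo}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}

\begin{document}

\title[Asymptotic dimension]{Asymptotic dimension of mapping class groups and Thurston's shear coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the mapping class group of a closed surface of genus $g\geq2$ has asymptotic dimension at most $9g-9$, so that this dimension grows \emph{linearly} with the genus. The proof rests on the convexity of length functions in Thurston's shear coordinates. The same bound follows for Teichm\"uller space with Teichm\"uller's metric.
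\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Bestvina, Bromberg and Fujiwara \cite{BBF15} proved that mapping class groups have finite asymptotic dimension.
The best general upper bound we know of is due to Behrstock, Hagen and Sisto \cite{BHS17}.
It builds on the linear bound of Bestvina and Bromberg \cite{BB19} for the curve complex.
It is \emph{quadratic} in the genus, because curve complexes contribute at every level of the hierarchy of subsurfaces.
From below, the asymptotic dimension is bounded by the virtual cohomological dimension \cite{Dra09}, which equals $4g-5$ for a closed surface of genus $g\geq 2$ \cite{Harer86}.
The two invariants agree in genus at most two \cite{BF08}.
These works leave open whether they agree in general, and even whether the asymptotic dimension grows linearly with the genus.

We settle the question of growth: the asymptotic dimension is at most three halves of the dimension of Teichm\"uller space.
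We do not determine its exact value.
The proof uses neither curve complexes nor subsurface projections, and it does not assume finiteness.

The main tool is the convexity of length functions in shear coordinates.
It was established by Th\'eret \cite{Theret14} for arbitrary complete geodesic laminations, after Bestvina, Bromberg, Fujiwara and Souto \cite{BBFS13} had treated laminations with finitely many leaves.
Convexity provides a compact subset of Teichm\"uller space \emph{all} of whose translates under the mapping class group are convex bodies in one and the same vector space.
Each mapping class is thereby represented by an ellipsoid, and nearby mapping classes have comparable ellipsoids.
We then slice this family of ellipsoids along a flag of affine subspaces.\\

Here is the plan of the paper.
Section \ref{section:asdim} contains two elementary lemmas on asymptotic dimension.
Section \ref{section:shear} states the results on shear coordinates that we quote.
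In Section \ref{section:ellipsoids} we use convexity to attach an ellipsoid to each mapping class.
The slicing is carried out in Section \ref{section:main}, where the main theorem is proved.
The last section deals with Teichm\"uller's metric.\\

Let us now state the results precisely.

Let $(Z,d)$ be a metric space.
An \textbf{$r$-chain} is a finite sequence of points of $Z$ in which consecutive points are at distance at most $r$.
A colouring of a subset of $Z$ is \textbf{$(r,D)$-bounded} if every monochromatic $r$-chain in that subset has diameter at most $D$.
Gromov's \textbf{asymptotic dimension} $\asdim Z$ is the least integer $k\geq0$ such that, for every $r>0$, the space $Z$ has an $(r,D)$-bounded colouring with $k+1$ colours for some finite $D$.
A finitely generated group is given a word metric, and its asymptotic dimension does not depend on the generating set.

Throughout, $\Sigma$ is a closed, connected, oriented surface of genus $g\geq2$.
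Its \textbf{mapping class group} $\Mod(\Sigma)$ is the group of isotopy classes of orientation-preserving homeomorphisms of $\Sigma$.

\begin{theorem}
\label{theorem_principal}
The mapping class group of the closed surface $\Sigma$ of genus $g\geq 2$ satisfies
$$
4g-5\leq\asdim\Mod(\Sigma)\leq 9g-9.
$$
\end{theorem}

Only the upper bound is new.
It extends to punctured surfaces and to Teichm\"uller spaces.
The \textbf{complexity} of a surface $S$ of genus $g$ with $p$ punctures is $\xi(S)=3g-3+p$.

\begin{corollary}
\label{corollary_principal}
Let $S$ be a connected, oriented surface of finite type and negative Euler characteristic.
Both $\Mod(S)$ and the Teichm\"uller space $\T(S)$, equipped with Teichm\"uller's metric, have asymptotic dimension at most $3\,\xi(S)$.
\end{corollary}

\section{Asymptotic dimension of families of subsets}
\label{section:asdim}

We fix a metric space $(Z,d)$.
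For a family $\mathcal{A}$ of subsets of $Z$, we write $\asdim\mathcal{A}\leq k$ if for every $r>0$ there is a single number $D$ such that every member of $\mathcal{A}$ has an $(r,D)$-bounded colouring with colours $0,\ldots,k$.
Colourings restrict to subsets, so adding to $\mathcal{A}$ all subsets of its members does not change $\asdim\mathcal{A}$.

The two lemmas below are forms of the union theorem and of the Hurewicz theorem for asymptotic dimension \cite{BD06}, \cite{BD08}, \cite{BDLM08}.
We include proofs because we need uniformity over families.

\subsection{Unions}

\begin{lemma}
\label{lemma:union}
Suppose that $A$ has an $(r,D)$-bounded colouring and that $B$ has a $(D+2r,D')$-bounded colouring.
Colour $A\cup B$ by using the second colouring on $B$ and the first one on $A\setminus B$.
The result is $(r,D'+2D+2r)$-bounded.

Consequently, if $\asdim\mathcal{B}\leq k$ and $N$ is fixed, the family of unions of $N$ members of $\mathcal{B}$ has asymptotic dimension at most $k$.
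\end{lemma}

\begin{proof}
Consider a monochromatic $r$-chain in $A\cup B$.
Each of its maximal subchains lying in $A\setminus B$ has diameter at most $D$.
If the chain avoids $B$, we are done.
Otherwise, its points in $B$ form a monochromatic $(D+2r)$-chain, which has diameter at most $D'$, and each of its other points is within distance $D+r$ of one of these.
This proves the first assertion.
The second follows by induction on $N$.
\end{proof}

\subsection{Slicing by a real function}

\begin{lemma}
\label{lemma:slicing}
Let $\mathcal{A}$ and $\mathcal{B}$ be families of subsets of $Z$, let $\delta>0$, and let $\rho:(0,\infty)\to[0,\infty)$ be a function.
Suppose that each $A\in\mathcal{A}$ carries a function $f:A\to\R$ such that
\begin{enumerate}
\item $|f(z)-f(w)|\leq\rho(r)$ whenever $z,w\in A$ and $d(z,w)\leq r$;
\item $f^{-1}([a,a+\delta])\in\mathcal{B}$ for every $a\in\R$.
\end{enumerate}
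If $\asdim\mathcal{B}\leq k$, then $\asdim\mathcal{A}\leq k+1$.
\end{lemma}

\begin{proof}
Fix $r>0$ and set $s=\rho(r)+1$ and $S=2(k+1)s$.
Cut $A\in\mathcal{A}$ into the slabs
$$
A_i=f^{-1}\big([iS,(i+1)S)\big),\qquad i\in\mathbb{Z}.
$$
Each slab lies in a union of $\lceil S/\delta\rceil$ members of $\mathcal{B}$.
By Lemma \ref{lemma:union} there are $D$ and $D'$, independent of $A$ and $i$, such that each even slab has an $(r,D)$-bounded colouring and each odd slab has a $(D+2r,D')$-bounded colouring, with colours $0,\ldots,k$.
Together they form a first colouring of $A$.
A set on which $f$ varies by less than $S$ lies in two consecutive slabs.
So Lemma \ref{lemma:union} gives:
\begin{itemize}
\item[$(*)$] an $r$-chain which is monochromatic for the first colouring, and on which $f$ varies by less than $S$, has diameter at most $D''=D'+2D+2r$.
\end{itemize}

For $c\in\{0,\ldots,k\}$, we call \emph{$c$-bands} the intervals
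$$
[\,iS+2cs,\ iS+(2c+1)s\,),\qquad i\in\mathbb{Z}.
$$
All bands have length $s$, and any two of them are at distance at least $s$.
For each $c$, give the new colour $k+1$ to the points of colour $c$ whose image under $f$ lies in a $c$-band.

Consider an $r$-chain which is monochromatic for this second colouring.
At each step of the chain, $f$ changes by less than $s$.
If the colour is $c\leq k$, the values of $f$ avoid the $c$-bands, so they stay between two consecutive $c$-bands and $(*)$ applies.
If the colour is $k+1$, the values of $f$ stay in a single band.
The chain was then monochromatic for the first colouring, and $(*)$ applies again.
The second colouring is therefore $(r,D'')$-bounded.
\end{proof}

\section{Thurston's shear coordinates}
\label{section:shear}

From now on we write
$$
\Gamma=\Mod(\Sigma),\qquad \xi=3g-3,\qquad n=2\xi=6g-6.
$$
We fix a finite generating set of $\Gamma$ and denote the left-invariant word metric by $d(\phi,\psi)=|\phi^{-1}\psi|$.

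\subsection{Teichm\"uller space}

The group $\Gamma$ acts properly discontinuously on the Teichm\"uller space $\T(\Sigma)$; see \cite{FM12}.
The length functions of essential simple closed curves satisfy
$$
\ell_{\phi\gamma}(\phi X)=\ell_{\gamma}(X)\qquad(\phi\in\Gamma,\ X\in\T(\Sigma)).
$$
The action preserves the Weil--Petersson metric, which is K\"ahler.
We denote the Weil--Petersson norm of a tangent vector $u$ by $\|u\|$.

\subsection{Three properties of shear coordinates}

We fix once and for all a \textbf{complete} geodesic lamination $\mu$, that is, one that cuts $\Sigma$ into ideal triangles.
Any choice will do, for instance a completion of a pants decomposition.
The shears between the ideal triangles define the \textbf{shear coordinates}
$$
\sigma:\T(\Sigma)\longrightarrow V,
$$
where $V$ is the $n$-dimensional real vector space of transverse cocycles for $\mu$.
The following three theorems are all that we need to know about $\sigma$.

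\begin{theo}[Thurston \cite{Thurston86}, Bonahon \cite{Bonahon96}]
The map $\sigma$ is a real-analytic diffeomorphism onto an open convex cone of $V$.
\end{theo}

\begin{theo}[S\"ozen--Bonahon \cite{SB01}]
The Weil--Petersson K\"ahler form equals $\sigma^{*}\omega$, where $\omega$ is a constant symplectic form on $V$, namely a multiple of Thurston's intersection form.
\end{theo}

\begin{theo}[Th\'eret \cite{Theret14}; \cite{BBFS13} when $\mu$ has finitely many leaves]
For every essential simple closed curve $\gamma$, the function $\ell_{\gamma}\circ\sigma^{-1}$ is convex on $\sigma(\T(\Sigma))$.
\end{theo}

\subsection{Triangular frames}

Choose a basis $e_1,\ldots,e_n$ of $V$ such that $\omega(e_i,e_{n+1-i})=1$ for $i\leq\xi$, and $\omega(e_i,e_j)=0$ for $i+j\neq n+1$.
We use it to identify $V$ with $\R^{n}$.
We denote the Euclidean norm and the associated operator norm by $|\cdot|$, and the closed ball of radius $R$ about the origin by $\B(R)$.
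By the theorem of S\"ozen and Bonahon, $\sigma$ carries the Weil--Petersson volume to Lebesgue measure.

\begin{lemma}
\label{lemma:frame}
For each $X\in\T(\Sigma)$ there is a lower triangular matrix $T$, with positive diagonal entries $t_1,\ldots,t_n$, such that
$$
\|u\|=|T^{-1}d\sigma_X(u)|\quad\text{for every tangent vector $u$ at $X$},
$$
and such that $t_i\,t_{n+1-i}=1$ for all $i$. In particular, $\det T=1$.
\end{lemma}

\begin{proof}
Since the metric is K\"ahler, the tangent space at $X$ has an orthonormal basis in which the K\"ahler form has the same matrix as $\omega$ has in the basis $(e_i)$.
Hence $\|u\|=|M^{-1}d\sigma_X(u)|$ for some matrix $M$ preserving $\omega$.
The Iwasawa decomposition of the symplectic group gives $M=TO$, where $O$ is orthogonal and where $T$ preserves $\omega$ and is lower triangular with positive diagonal.
Then $|M^{-1}v|=|T^{-1}v|$ for all $v$.

The vector $Te_i-t_ie_i$ is a combination of the $e_j$ with $j>i$.
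So for $i\leq\xi$ we have $1=\omega(Te_i,Te_{n+1-i})=t_i\,t_{n+1-i}$.
\end{proof}

\section{Convexity attaches ellipsoids to mapping classes}
\label{section:ellipsoids}

We fix a base point $X_0\in\T(\Sigma)$.
For $\phi\in\Gamma$ we set $x_\phi=\sigma(\phi X_0)$, and we let $T_\phi$ be a matrix given by Lemma \ref{lemma:frame} at the point $\phi X_0$.
The group $\Gamma$ does not act linearly in shear coordinates.
Nevertheless, we are going to see that the images $\sigma(\phi K)$ of a suitable compact set $K$ have the shape of the ellipsoids $T_\phi\B(1)$, with constants independent of $\phi$.

\subsection{A finite family of curves}

\begin{lemma}
\label{lemma:curves}
There are a finite family $\mathcal{C}$ of simple closed curves and a number $c>0$ such that
\begin{enumerate}
\item $\max_{\gamma\in\mathcal{C}}d\ell_\gamma(u)\geq c\,\|u\|$ for every tangent vector $u$ at $X_0$;
\item the function $\max_{\gamma\in\mathcal{C}}\ell_\gamma$ has compact sublevel sets in $\T(\Sigma)$.
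\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1]{Thurston86}, the map $\lambda\mapsto d\log\ell_\lambda$ embeds the space of projective measured laminations in the cotangent space at $X_0$ as the boundary of a convex neighbourhood of the origin.
Simple closed curves are dense among projective measured laminations.
So for every unit vector $u$ at $X_0$ there is a simple closed curve $\gamma$ with $d\ell_\gamma(u)>0$.
Compactness of the unit sphere now gives a finite family satisfying (1).

We enlarge this family so that it fills $\Sigma$.
The sum of its length functions is then proper \cite[Lemma 3.1]{Kerckhoff83}, which gives (2).
\end{proof}

We set
$$
K=\{Y\in\T(\Sigma)\ :\ \ell_\gamma(Y)\leq\ell_\gamma(X_0)+1\ \text{for all }\gamma\in\mathcal{C}\}.
$$
This is a compact neighbourhood of $X_0$.

\subsection{Outer ellipsoids}

Our first use of convexity is the fact that a convex function lies above its tangent planes.

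\begin{proposition}
\label{proposition:outer}
For every compact set $L\subset\T(\Sigma)$ there is a number $R_L$ such that
$$
\sigma(\phi L)\subset x_\phi+T_\phi\B(R_L)\qquad\text{for all }\phi\in\Gamma.
$$
\end{proposition}

\begin{proof}
Let $Y\in L$ and $\phi\in\Gamma$.
Let $u$ be the tangent vector at $\phi X_0$ such that $d\sigma(u)=\sigma(\phi Y)-x_\phi$.
Let $u_0$ be the tangent vector at $X_0$ that $\phi$ sends to $u$.
For each $\gamma\in\mathcal{C}$, the function $\ell_{\phi\gamma}\circ\sigma^{-1}$ is convex along the segment from $x_\phi$ to $\sigma(\phi Y)$.
Therefore
$$
d\ell_\gamma(u_0)=d\ell_{\phi\gamma}(u)\leq\ell_{\phi\gamma}(\phi Y)-\ell_{\phi\gamma}(\phi X_0)\leq\ell_\gamma(Y).
$$
By Lemmas \ref{lemma:frame} and \ref{lemma:curves},
$$
\big|T_\phi^{-1}(\sigma(\phi Y)-x_\phi)\big|=\|u\|=\|u_0\|\leq\frac1c\,\max_{\gamma\in\mathcal{C}}\,\max_{L}\,\ell_\gamma .
$$
We take $R_L$ to be the right-hand side.
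\end{proof}

\subsection{Inner ellipsoids}

Our second use of convexity is the fact that a convex function has convex sublevel sets.

\begin{proposition}
\label{proposition:inner}
There are a number $\epsilon>0$ and points $y_\phi\in V$ such that
$$
y_\phi+T_\phi\B(\epsilon)\subset\sigma(\phi K)\qquad\text{for all }\phi\in\Gamma.
$$
\end{proposition}

\begin{proof}
The set $\phi K$ is defined by upper bounds on the functions $\ell_{\phi\gamma}$, $\gamma\in\mathcal{C}$.
Hence $\sigma(\phi K)$ is compact and convex, and so is
$$
P_\phi=T_\phi^{-1}\big(\sigma(\phi K)-x_\phi\big).
$$
Proposition \ref{proposition:outer} gives $P_\phi\subset\B(R_K)$.
Since $\det T_\phi=1$, the Lebesgue measure of $P_\phi$ is the Weil--Petersson volume of $\phi K$.
This equals the volume $v>0$ of $K$.

By John's theorem \cite{John48}, $P_\phi$ contains an ellipsoid of volume at least $n^{-n}v$.
All semi-axes of this ellipsoid are at most $R_K$.
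So the smallest one is at least
$$
\epsilon=\frac{v}{n^{n}\,\kappa_n\,R_K^{\,n-1}},
$$
where $\kappa_n$ is the volume of $\B(1)$.
Thus $P_\phi$ contains a ball $z_\phi+\B(\epsilon)$, and we set $y_\phi=x_\phi+T_\phi z_\phi$.
\end{proof}

\subsection{Ellipsoids and the word metric}

The next statement, together with the triangular form of the matrices $T_\phi$ and the relation between their diagonal entries, is all that we retain from the geometry of surfaces.

\begin{proposition}
\label{proposition:comparison}
The pairs $(y_\phi,T_\phi)$ have the following properties.
\begin{enumerate}
\item For every $r>0$ there is $C(r)\geq1$ such that $d(\phi,\psi)\leq r$ implies
$$
|T_\phi^{-1}(y_\psi-y_\phi)|\leq C(r)\qquad\text{and}\qquad|T_\phi^{-1}T_\psi|\leq C(r).
$$
\item There is a number $D_0$ such that, for every $x\in V$, the set
$$
\{\phi\in\Gamma\ :\ |T_\phi^{-1}(y_\phi-x)|\leq\epsilon\}
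$$
has diameter at most $D_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $L$ be the union of the sets $\theta K$ over the finitely many $\theta\in\Gamma$ of word length at most $r$.
If $d(\phi,\psi)\leq r$, both $\phi K$ and $\psi K$ lie in $\phi L$.
By Propositions \ref{proposition:outer} and \ref{proposition:inner}, the ellipsoid $x_\phi+T_\phi\B(R_L)$ contains the point $y_\phi$ and the ellipsoid $y_\psi+T_\psi\B(\epsilon)$.
Applying $T_\phi^{-1}$ and comparing diameters, we get
$$
|T_\phi^{-1}(y_\psi-y_\phi)|\leq2R_L\qquad\text{and}\qquad\epsilon\,|T_\phi^{-1}T_\psi|\leq R_L.
$$

(2) If $\phi$ and $\psi$ belong to the set in question, then $x\in\sigma(\phi K)\cap\sigma(\psi K)$ by Proposition \ref{proposition:inner}.
As $\sigma$ is injective, $\phi^{-1}\psi K$ meets $K$.
The action is properly discontinuous, so $\phi^{-1}\psi$ lies in a finite subset of $\Gamma$ that does not depend on $x$.
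\end{proof}

\section{Asymptotic dimension of mapping class groups}
\label{section:main}

Let $b_i(\phi)$ be the logarithm of the $i$-th diagonal entry of $T_\phi$.
By Lemma \ref{lemma:frame},
\begin{equation}
\label{equation:symmetry}
b_{n+1-i}=-b_i\qquad(1\leq i\leq n).
\end{equation}
We first treat the subsets of $\Gamma$ on which all the $b_i$ are nearly constant, and then let the $b_i$ vary.
Separating the diagonal part from the unipotent part in this way is the usual method for symmetric spaces; see \cite{CG04}, \cite{BD08}.
Here, however, we never slice along the off-diagonal entries of $T_\phi$, whose number is quadratic in $g$.
Proposition \ref{proposition:comparison}(2) makes this unnecessary.

\subsection{Subsets with nearly constant diagonal}

For $\beta\in\R^{n}$, set
$$
\Gamma_\beta=\{\phi\in\Gamma\ :\ |b_i(\phi)-\beta_i|\leq1\ \text{for }1\leq i\leq n\}.
$$
For $\phi\in\Gamma_\beta$, let $H_\phi$ be the diagonal matrix with entries $\exp(\beta_i-b_i(\phi))$, and let $U_\phi=T_\phi H_\phi$.
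We leave the dependence on $\beta$ implicit.
Both $H_\phi$ and $H_\phi^{-1}$ have norm less than $3$.
The matrix $U_\phi$ is lower triangular, and its diagonal entries $\exp(\beta_i)$ are \emph{the same for all} $\phi\in\Gamma_\beta$.

For $x\in V$, define a map $w^{x}=(w^{x}_1,\ldots,w^{x}_n):\Gamma_\beta\to\R^{n}$ by
$$
w^{x}(\phi)=U_\phi^{-1}(y_\phi-x).
$$
It gives the position of $y_\phi$ relative to $x$, read in the frame of $\phi$.
Set $\delta=\epsilon/(3n)$.
For $0\leq j\leq n$, let
$$
\Gamma_{\beta,x,j}=\{\phi\in\Gamma_\beta\ :\ |w^{x}_i(\phi)|\leq\delta\ \text{for }1\leq i\leq j\}.
$$
Let $\mathcal{B}_j$ be the family of all subsets of the sets $\Gamma_{\beta,x,j}$, where $\beta$ and $x$ are arbitrary.
In particular, $\mathcal{B}_0$ consists of the subsets of the sets $\Gamma_\beta$.

\begin{proposition}
\label{proposition:unipotent}
We have $\asdim\mathcal{B}_j\leq n-j$ for $0\leq j\leq n$.
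\end{proposition}

\begin{proof}
We argue by downward induction on $j$.
If $\phi\in\Gamma_{\beta,x,n}$, then
$$
|T_\phi^{-1}(y_\phi-x)|=|H_\phi\,w^{x}(\phi)|\leq3n\delta=\epsilon.
$$
By Proposition \ref{proposition:comparison}(2), the members of $\mathcal{B}_n$ have diameter at most $D_0$.
Hence $\asdim\mathcal{B}_n=0$.

Now let $1\leq j\leq n$ and let $A\subset\Gamma_{\beta,x,j-1}$.
We check the two hypotheses of Lemma \ref{lemma:slicing} for the function $f=w^{x}_j$ on $A$, with $\mathcal{A}=\mathcal{B}_{j-1}$ and $\mathcal{B}=\mathcal{B}_j$.

Let $\phi,\psi\in A$ with $d(\phi,\psi)\leq r$.
We have
$$
w^{x}(\phi)=N\,w^{x}(\psi)+U_\phi^{-1}(y_\phi-y_\psi),\qquad\text{where }N=U_\phi^{-1}U_\psi=H_\phi^{-1}T_\phi^{-1}T_\psi H_\psi.
$$
Proposition \ref{proposition:comparison}(1) gives $|N|\leq9C(r)$ and $|U_\phi^{-1}(y_\phi-y_\psi)|\leq3C(r)$.
The matrix $N$ is lower triangular and its diagonal entries equal $1$.
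Taking $j$-th coordinates, we obtain
$$
|f(\phi)-f(\psi)|\leq\sum_{i<j}|N_{ji}|\,|w^{x}_i(\psi)|+3C(r)\leq(9n\delta+3)\,C(r).
$$
This bound does not depend on $A$, $\beta$ or $x$, so the first hypothesis holds.

Let $a\in\R$ and set $x'=x+a\exp(\beta_j)\,e_j$.
For every $\phi\in\Gamma_\beta$, the first $j-1$ coordinates of $U_\phi^{-1}e_j$ vanish and its $j$-th coordinate is $\exp(-\beta_j)$.
Therefore
$$
w^{x'}_i=w^{x}_i\quad\text{for }i<j,\qquad\text{and}\qquad w^{x'}_j=w^{x}_j-a.
$$
It follows that $f^{-1}([a,a+\delta])$ is contained in $\Gamma_{\beta,x',j}$, so it belongs to $\mathcal{B}_j$.
This is the second hypothesis.

Lemma \ref{lemma:slicing} gives $\asdim\mathcal{B}_{j-1}\leq n-j+1$, which completes the induction.
\end{proof}

\subsection{Letting the diagonal vary}

We can now prove the upper bound of Theorem \ref{theorem_principal}.

\begin{theorem}
\label{theorem:main}
We have $\asdim\Mod(\Sigma)\leq n+\xi=9g-9$.
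\end{theorem}

\begin{proof}
The diagonal entries of the triangular matrix $T_\phi^{-1}T_\psi$ are the numbers $\exp(b_i(\psi)-b_i(\phi))$.
Applying Proposition \ref{proposition:comparison}(1) to $(\phi,\psi)$ and to $(\psi,\phi)$, we get
\begin{equation}
\label{equation:diagonal}
|b_i(\phi)-b_i(\psi)|\leq\log C(r)\qquad\text{whenever }d(\phi,\psi)\leq r.
\end{equation}

For $0\leq j\leq\xi$, let $\mathcal{A}_j$ be the family of subsets of $\Gamma$ on which each of the functions $b_1,\ldots,b_j$ takes its values in a closed interval of length $1$.
By \eqref{equation:symmetry}, every member of $\mathcal{A}_\xi$ is contained in some $\Gamma_\beta$.
Proposition \ref{proposition:unipotent} thus gives
$$
\asdim\mathcal{A}_\xi\leq\asdim\mathcal{B}_0\leq n.
$$
For $1\leq j\leq\xi$, inequality \eqref{equation:diagonal} allows us to apply Lemma \ref{lemma:slicing} to the families $\mathcal{A}_{j-1}$ and $\mathcal{A}_j$, with $f=b_j$ and with intervals of length $1$.
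Hence $\asdim\mathcal{A}_{j-1}\leq\asdim\mathcal{A}_j+1$.
After $\xi$ steps we obtain $\asdim\mathcal{A}_0\leq n+\xi$, and $\Gamma$ itself is a member of $\mathcal{A}_0$.
\end{proof}

For the lower bound of Theorem \ref{theorem_principal}, recall that a torsion-free subgroup of finite index in $\Gamma$ has a finite classifying space and has cohomological dimension $4g-5$ \cite{Harer86}.
The cohomological dimension of a group with a finite classifying space does not exceed its asymptotic dimension \cite{Dra09}.

\begin{remark}
The proof spends $6g-6$ dimensions on the position of an ellipsoid and $3g-3$ on its diagonal.
We do not know how to remove the second contribution.
The method does not decide whether $\asdim\Mod(\Sigma)=4g-5$.
\end{remark}

\subsection{Punctured surfaces}

Punctures are handled with the Birman exact sequence, as in \cite{BF08}.
Let $S_{g,p}$ denote the surface of genus $g$ with $p$ punctures, where now $g\geq0$ and $2g-2+p>0$.

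\begin{corollary}
\label{corollary:punctures}
For $g\geq2$ and $p\geq1$ we have $\asdim\Mod(S_{g,p})\leq9g-8+p$.
In all cases, $\asdim\Mod(S_{g,p})\leq3\,\xi(S_{g,p})$.
\end{corollary}

\begin{proof}
We may replace each group by its finite-index subgroup $\PMod$ that fixes every puncture.
When $S_{g,p-1}$ has negative Euler characteristic, there is an exact sequence \cite{FM12}
$$
1\longrightarrow\pi_1(S_{g,p-1})\longrightarrow\PMod(S_{g,p})\longrightarrow\PMod(S_{g,p-1})\longrightarrow1.
$$
The asymptotic dimension of an extension of finitely generated groups is at most the sum of those of the kernel and of the quotient \cite{BD06}.
The kernel above has asymptotic dimension $2$ if $p=1$.
If $p\geq2$ it is free, so it has asymptotic dimension $1$.

For $g\geq2$ and $p\geq1$, Theorem \ref{theorem:main} thus gives the bound $9g-9+2+(p-1)$, which is at most $3(3g-3+p)$.
For $g=1$ we start from the virtually free group $\Mod(S_{1,1})=\mathrm{SL}_2(\mathbb{Z})$, and for $g=0$ from the trivial group $\PMod(S_{0,3})$.
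In both cases we get the bound $\xi(S_{g,p})$.
\end{proof}

\section{An application to Teichm\"uller's metric}

Let $S=S_{g,p}$ and let $d_T$ be Teichm\"uller's metric on $\T(S)$.
We pass from the group to the space by means of Minsky's product regions, as is done for finiteness in \cite{BBF15}.
The point is that the linear bound survives this passage unchanged.

For a family $\alpha$ of $k$ disjoint, pairwise non-isotopic, essential and non-peripheral simple closed curves, and for a small number $\eta_0>0$, set
$$
\mathrm{Thin}(\alpha)=\{X\in\T(S)\ :\ \ell_\gamma(X)\leq\eta_0\ \text{for all }\gamma\in\alpha\}.
$$
We fix $\eta_0$, depending on $S$, small enough for the first two of the following facts to hold.
\begin{itemize}
\item Distinct simple closed geodesics of length at most $\eta_0$ are disjoint, by the collar lemma. So there are at most $\xi(S)$ of them.
\item (Minsky \cite[Theorem 6.1]{Minsky96}.) Let $S_1,\ldots,S_q$ be the components of $S\setminus\alpha$, viewed as punctured surfaces. There is a map from $(\mathrm{Thin}(\alpha),d_T)$ to
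$$
\T(S_1)\times\cdots\times\T(S_q)\times(\mathbb{H}^{2})^{k}
$$
that changes distances by a bounded additive amount. The target carries the supremum of the Teichm\"uller metrics and of hyperbolic metrics of curvature $-4$.
\item (Wolpert \cite[Lemma 3.1]{Wolpert79}.) We have $\ell_\gamma(Y)\leq e^{2d_T(X,Y)}\ell_\gamma(X)$ for all $X$, $Y$ and $\gamma$.
\item (Mumford; see \cite{FM12}.) For every $\eta>0$, the group $\Mod(S)$ acts cocompactly on the set of points of $\T(S)$ without closed geodesics shorter than $\eta$.
\end{itemize}
We also use that asymptotic dimension is monotone under coarse embeddings and subadditive under products, and that $\asdim\mathbb{H}^2=2$; see \cite{BD08}.

\begin{theorem}
\label{theorem:teichmuller}
We have $\asdim(\T(S),d_T)\leq3\,\xi(S)$.
\end{theorem}

\begin{proof}
We argue by induction on $m=\xi(S)$.
If $m=0$, the space is a point.

Let $m\geq1$ and let $\alpha$ consist of $k\geq1$ curves.
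The complexities of the components of $S\setminus\alpha$ add up to $m-k$.
By Minsky's theorem and the induction hypothesis,
$$
\asdim\mathrm{Thin}(\alpha)\leq3(m-k)+2k\leq3m.
$$
There are finitely many families $\alpha$ up to the action of $\Mod(S)$, which is isometric.
So the family of all the sets $\mathrm{Thin}(\alpha)$ with $\alpha\neq\emptyset$ has asymptotic dimension at most $3m$.

For $0\leq k\leq m$ and $0<\eta\leq\eta_0$, let $W_k(\eta)$ be the set of points of $\T(S)$ having at most $k$ simple closed geodesics of length less than $\eta$.
We show by induction on $k$ that $\asdim W_k(\eta)\leq3m$ for all $\eta$.
This suffices, since $W_m(\eta_0)=\T(S)$.

The group $\Mod(S)$ acts properly and cocompactly by isometries on the proper metric space $W_0(\eta)$.
If this space is not empty, it is therefore coarsely equivalent to the group.
So the case $k=0$ follows from Corollary \ref{corollary:punctures}.

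Let $k\geq1$ and $r>0$.
Set $\eta'=e^{-2r}\eta$ and
$$
A=W_k(\eta)\setminus W_{k-1}(\eta').
$$
A point $X\in A$ has exactly $k$ simple closed geodesics shorter than $\eta'$, and no other one shorter than $\eta$.
Denote this family of geodesics by $\alpha(X)$.
If $X,Y\in A$ and $d_T(X,Y)\leq r$, Wolpert's inequality shows that the curves of $\alpha(X)$ are shorter than $\eta$ on $Y$.
Hence $\alpha(X)=\alpha(Y)$, and $\alpha$ is constant along every $r$-chain in $A$.

Choose $(r,D)$-bounded colourings with $3m+1$ colours of all the sets $\mathrm{Thin}(\alpha)$ with $\alpha\neq\emptyset$, for a common $D$.
Give each $X\in A$ the colour it has in $\mathrm{Thin}(\alpha(X))$.
By the preceding paragraph, this colouring of $A$ is $(r,D)$-bounded.
By the induction hypothesis on $k$, the set $W_{k-1}(\eta')$ has a $(D+2r,D')$-bounded colouring with $3m+1$ colours for some $D'$.
Since $W_k(\eta)\subset A\cup W_{k-1}(\eta')$, Lemma \ref{lemma:union} gives an $(r,D'+2D+2r)$-bounded colouring of $W_k(\eta)$ with $3m+1$ colours.
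As $r$ was arbitrary, $\asdim W_k(\eta)\leq3m$.
\end{proof}

Corollary \ref{corollary:punctures} and Theorem \ref{theorem:teichmuller} together prove Corollary \ref{corollary_principal}.

\begin{thebibliography}{99}

\bibitem{BHS17} Behrstock, J., Hagen, M. F., Sisto, A.:
\textsl{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups.}
Proc. London Math. Soc. \textbf{114} (2017), 890--926.

\bibitem{BD06} Bell, G., Dranishnikov, A.:
\textsl{A Hurewicz-type theorem for asymptotic dimension and applications to geometric group theory.}
Trans. Amer. Math. Soc. \textbf{358} (2006), 4749--4764.

\bibitem{BD08} Bell, G., Dranishnikov, A.:
\textsl{Asymptotic dimension.}
Topology Appl. \textbf{155} (2008), 1265--1296.

\bibitem{BF08} Bell, G., Fujiwara, K.:
\textsl{The asymptotic dimension of a curve graph is finite.}
J. London Math. Soc. \textbf{77} (2008), 33--50.

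\bibitem{BB19} Bestvina, M., Bromberg, K.:
\textsl{On the asymptotic dimension of the curve complex.}
Geom. Topol. \textbf{23} (2019), 2227--2276.

\bibitem{BBF15} Bestvina, M., Bromberg, K., Fujiwara, K.:
\textsl{Constructing group actions on quasi-trees and applications to mapping class groups.}
Publ. Math. IH\'ES \textbf{122} (2015), 1--64.

\bibitem{BBFS13} Bestvina, M., Bromberg, K., Fujiwara, K., Souto, J.:
\textsl{Shearing coordinates and convexity of length functions on Teichm\"uller space.}
Amer. J. Math. \textbf{135} (2013), 1449--1476.

\bibitem{Bonahon96} Bonahon, F.:
\textsl{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form.}
Ann. Fac. Sci. Toulouse Math. (6) \textbf{5} (1996), 233--297.

\bibitem{BDLM08} Brodskiy, N., Dydak, J., Levin, M., Mitra, A.:
\textsl{A Hurewicz theorem for the Assouad--Nagata dimension.}
J. London Math. Soc. \textbf{77} (2008), 741--756.

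\bibitem{CG04} Carlsson, G., Goldfarb, B.:
\textsl{On homological coherence of discrete groups.}
J. Algebra \textbf{276} (2004), 502--514.

\bibitem{Dra09} Dranishnikov, A.:
\textsl{Cohomological approach to asymptotic dimension.}
Geom. Dedicata \textbf{141} (2009), 59--86.

\bibitem{FM12} Farb, B., Margalit, D.:
\textsl{A Primer on Mapping Class Groups.}
Princeton Mathematical Series 49, Princeton University Press (2012).

\bibitem{Harer86} Harer, J. L.:
\textsl{The virtual cohomological dimension of the mapping class group of an orientable surface.}
Invent. Math. \textbf{84} (1986), 157--176.

\bibitem{John48} John, F.:
\textsl{Extremum problems with inequalities as subsidiary conditions.}
In Studies and Essays Presented to R. Courant, Interscience (1948), 187--204.

\bibitem{Kerckhoff83} Kerckhoff, S. P.:
\textsl{The Nielsen realization problem.}
Ann. of Math. \textbf{117} (1983), 235--265.

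\bibitem{Minsky96} Minsky, Y. N.:
\textsl{Extremal length estimates and product regions in Teichm\"uller space.}
Duke Math. J. \textbf{83} (1996), 249--286.

\bibitem{SB01} S\"ozen, Y., Bonahon, F.:
\textsl{The Weil--Petersson and Thurston symplectic forms.}
Duke Math. J. \textbf{108} (2001), 581--597.

\bibitem{Theret14} Th\'eret, G.:
\textsl{Convexity of length functions and Thurston's shear coordinates.}
arXiv:1408.5771 (2014).

\bibitem{Thurston86} Thurston, W. P.:
\textsl{Minimal stretch maps between hyperbolic surfaces.}
Preprint (1986), arXiv:math/9801039.

\bibitem{Wolpert79} Wolpert, S.:
\textsl{The length spectra as moduli for compact Riemann surfaces.}
Ann. of Math. \textbf{109} (1979), 323--351.

\end{thebibliography}
\end{document}
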